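# Spin gap of the two-chain Hubbard model at strong coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The half-filled two-chain Hubbard model is proved to have a spin gap at large repulsion $U$ for every nonzero ratio of interchain to intrachain hopping, including the isotropic case. The threshold for $U$ grows only as a power of the anisotropy. The gap is of order $t^2/U$ for every length, and the spin correlation length stays bounded as $U\to\infty$. The proof writes the partition function as a positive mixture of classical two-dimensional SU(2) models and uses no numerical input.

---

Ladder compounds such as SrCu$_2$O$_3$ are Mott insulators with a gap to magnetic excitations [1]. Their simplest electronic description is the two-chain Hubbard model. Noack, White and Scalapino [2] studied it numerically on lattices of up to $2\times32$ sites. At half filling they found a spin gap that falls as $t^2/U$ at large $U$, a spin correlation length that saturates, and much shorter-ranged pair correlations. Later numerical work [3] and weak-coupling renormalization group calculations [4] developed this picture.

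To our knowledge, proofs of the gap have been confined to the vicinity of solvable gapped points: nearly decoupled rungs [5] and the weakly interacting band insulator [6]. The recent computer-assisted proof of the Haldane gap [7] has been extended to the Heisenberg ladder with rung exchange four times the chain exchange, and to certain fermion models [8]. That method needs a Hermitian spatial transfer matrix and certified finite-size data. None of these results covers the isotropic Hubbard ladder or weakly coupled chains.

Here we prove the spin gap and the exponential decay of spin correlations for every hopping ratio at sufficiently large $U$, uniformly in the length.

We take an open ladder of $L$ rungs, with rung hopping $t_x>0$ and chain hopping $t_y\ge0$:

$$
H=-t_y\sum_{j,\lambda,\sigma}(c^\dagger_{j,\lambda\sigma}c_{j+1,\lambda\sigma}+{\rm h.c.})-t_x\sum_{j,\sigma}(c^\dagger_{j,1\sigma}c_{j,2\sigma}+{\rm h.c.})+\frac U2\sum_{j,\lambda}(n_{j,\lambda}-1)^2 .\tag{1}
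$$

At half filling this is the Hamiltonian of Ref. [2]. Put

$$t=\max(t_x,t_y),\qquad \rho=t_x/t,\qquad J=4t^2/U.$$

Let $E(N_\uparrow,N_\downarrow)$ be the lowest energy at given particle numbers, and let $\Delta_{\rm spin}=E(L+1,L-1)-E(L,L)$. The spin correlation in the half-filled ground state is $S_{\lambda\lambda'}(j,l)=4\langle S^z_{j,\lambda}S^z_{l,\lambda'}\rangle$.

**Theorem.** *There is an absolute constant $C_0$, and there are positive constants $\gamma,\xi,C_1$ depending only on $\rho$, such that for $U\ge C_0\,t\,\rho^{-32}$ and every $L$,*

$$
\gamma J\le\Delta_{\rm spin}\le C_0J,\qquad |S_{\lambda\lambda'}(j,l)|\le C_1e^{-|j-l|/\xi}.\tag{2}
$$

We use two known facts. The half-filled ground state is a unique singlet [9]. Also, by Grover's bound [10], changing the electron number from $2L$ by $m$ raises the lowest energy of (1) by at least

$$
|m|\sqrt{(U/2-3t)^2-18t^2}\qquad\text{if }U>6(1+\sqrt2)\,t .\tag{3}
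$$

So the singlet is the unique ground state in the whole Fock space.

The main obstacle is a sign problem. Reflection positivity between the chains requires flux $\pi$ per plaquette [11], and (1) has flux zero. We show that over a finite imaginary time the rung exchange outweighs the offending signs, even in a slightly complex SU(2) gauge field. In the spirit of Vafa and Witten [12], it then suffices to prove an estimate that is uniform in a positively weighted background field. That estimate is classical.

We begin by representing states as matrices, as in Ref. [9]. Order the fermion modes rung by rung, so that Fock space is a tensor product of 16-dimensional rung spaces. Write $H=H_0+\sum_XV_X$. Here $H_0$ is the interaction, and $V_X$ is the hopping on one rung, $X=\{j\}$, or on both chains between two rungs, $X=\{j,j+1\}$.

Let $\Theta_j$ be an antiunitary operator on rung $j$ that implements

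$$c_{j,1\sigma}\to i(-1)^jc^\dagger_{j,2\sigma},\qquad c_{j,2\sigma}\to-i(-1)^jc^\dagger_{j,1\sigma}.$$

It preserves the fermion parity of the rung and exchanges $\mathbf S_{j,1}$ with $-\mathbf S_{j,2}$, so it commutes with spin rotations. Its square is a scalar. The product $\bigotimes_j\Theta_j$ commutes with $H_0$ and every $V_X$.

Identify the four rung states having one electron per site with the $2\times2$ matrices ${\rm Mat}_2$, with the Hilbert–Schmidt product. The spin $\mathbf S_{j,1}$ acts as $x\mapsto\boldsymbol\sigma x/2$, and $\mathbf S_{j,2}$ as $x\mapsto-x\boldsymbol\sigma/2$. On these states $\Theta_j$ equals $x\mapsto x^\dagger$ after a choice of phase. Hence $\Theta_j^2=1$. The other twelve states form four doublets of energy $U/2$ and four singlets of energy $U$.

Now let $\mathbb C^4$ carry one doublet and two singlets. Under conjugation, ${\rm Mat}_4$ splits into $e_0=\mathbb 1/2$, four more singlets, four doublets and a triplet. Real representations with isomorphic complexifications are isomorphic. We can therefore embed the rung space isometrically in ${\rm Mat}_2\otimes{\rm Mat}_4$ so that rotations become conjugations ${\rm Ad}(g)$ and $\Theta_j$ becomes the adjoint. The singly occupied states go to ${\rm Mat}_2\otimes e_0$, and the others into $\mathbb 1\otimes e_0^\perp$.

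Extend $H_0$ to act on the second factor, with eigenvalue $0$ on $e_0$, $U/2$ on the doublets and $U$ on the rest. Extend $V_X$ by zero. The projection of each rung on its physical subspace is conserved. A sector containing unphysical rungs lies at least $U/2$ above the ground state, since replacing those rungs by singly occupied ones gives a trial state with the same hopping energy. The extension therefore leaves the ground state unchanged, and we use it from now on.

Operators are now linear maps on matrices. Call a map *real* if it commutes with the adjoint. Write $O\le O'$ if $O'-O$ is completely positive (CP), that is, of the form $x\mapsto\sum_m k_mxk_m^\dagger$. Products and tensor products of CP maps are CP. The trace of a CP map is $\sum_m|{\rm Tr}\,k_m|^2\ge0$.

We next extract the exchange by a similarity transformation of Kirkwood–Thomas type [13]. Let $P_X$ project on $e_0$ at all rungs of $X$, and put

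$$\Omega_X=-V_XP_X/U,\qquad \Omega=\sum_X\Omega_X .$$

The operator $\Omega_Y$ takes every rung of $Y$ out of $e_0$, so $\Omega_X\Omega_Y=0$ when $X$ and $Y$ overlap. Thus all the $\Omega_X$ commute. Since $[H_0,\Omega]=U\Omega$,

$$e^{-\Omega}He^{\Omega}=H_0+\sum_X\left(e^{-\Omega}V_Xe^{\Omega}-V_XP_X\right).$$

The term labelled $X$ is supported on the set $X^+$ consisting of $X$ and its neighbors, which has at most four rungs. It equals $V_X(1-P_X)+[V_X,\Omega]+O(t^3/U^2)$. With $P=P_{X^+}$,

$$P[V_X,\Omega]P=-PV_X^2P/U=h_XP,$$

where the following operators act on the ${\rm Mat}_2$ factors only:

$$h_j=\rho^2J\left(\mathbf S_{j,1}\cdot\mathbf S_{j,2}-\tfrac14\right),\qquad h_{j,j+1}=\frac{4t_y^2}U\sum_\lambda\left(\mathbf S_{j,\lambda}\cdot\mathbf S_{j+1,\lambda}-\tfrac14\right).$$

Each term changes $H_0$ by a multiple of $U$ and lowers it by at most $U$. Set $W=(t/U)^{H_0/2U}e^{-\Omega}$ and $H'=WHW^{-1}$. Whenever $(t/U)^{1/2}\le\varepsilon\le1$, we obtain

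$$
H'=H_0+\sum_X(h_X+\Phi_X),\qquad \|\Phi_X(1-P_{X^+})\|\le C\varepsilon U,\qquad\|\Phi_XP_{X^+}\|\le C\varepsilon J .\tag{4}
$$

All terms are real and rotation invariant.

For link variables $a_j=g_jg_{j+1}^{-1}\in{\rm SL}(2,\mathbb C)$, define $H'(a)=GH'G^{-1}$ with $G=\bigotimes_j{\rm Ad}(g_j)$. Each local term depends only on the links inside its support. We shall take $a_j=e^{\varepsilon\mathbf n_j\cdot\boldsymbol\sigma}$, with independent uniformly distributed unit vectors $\mathbf n_j$, and denote their average by a bar. These links change each term by a relative amount $O(\varepsilon)$ and leave $H_0$ and the $P_X$ fixed. So (4) still holds, with the changes absorbed in $\Phi_X$. Conjugating by the adjoint reverses every $\mathbf n_j$, so averaged maps are real. Finally, let $\Lambda=\overline{{\rm Ad}(e^{\varepsilon\mathbf n\cdot\boldsymbol\sigma})}$ on one rung.

With $R$ a large absolute constant, choose

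$$
q=R^3/\rho^2,\qquad \tau=\frac1{\rho^2q^2J},\qquad\varepsilon=(Rq)^{-8},\qquad C_0=R^{64}.\tag{5}
$$

The hypothesis of the theorem is then $t/U\le\varepsilon^2$. Both $\varepsilon$ and $\tau J$ depend only on $\rho$.

**Lemma 1.** *Let $O_1,O_2$ be real maps of norm at most $\varepsilon$, each supported on at most three consecutive rungs. Then*

$$\overline{e^{-\tau H'(a)}}\;\Lambda^{\otimes L}(1+O_1)(1+O_2)$$

*is CP.*

*Proof.* Constants $C$ in this proof are absolute and independent of $R$. Let $H_\parallel=\sum_jh_{j,j+1}$. The map $e^{-\tau H_\parallel}$ has the form $x\mapsto kxk^\dagger$. Write the map in the lemma as $e^{-\tau H_\parallel}M$. It suffices to show that $M$ is CP.

We need a norm adapted to this question. Choose an orthonormal eigenbasis of $H_0$ in ${\rm Mat}_4$ containing $e_0$, and label product basis vectors by $\eta$. A map is then a matrix with entries

$$O_{\eta'\eta}:\ x\mapsto\sum_{\alpha,\beta}c^{\alpha\beta}_{\eta'\eta}\,\sigma^\alpha x\sigma^\beta,$$

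where $\sigma^\alpha$ is a Pauli string with $|\alpha|$ nonidentity factors. Define

$$\|O\|_q=\max_\eta\sum_{\eta',\alpha,\beta}|c^{\alpha\beta}_{\eta'\eta}|\,q^{|\alpha|+|\beta|}.$$

This norm is submultiplicative. On $m\le4$ rungs it satisfies $\|O\|_q\le Cq^{2m}\|O\|$.

Let $\mathcal N$ be the one-rung CP map whose operators $k_m$ are $q^{-|\alpha|}\sigma^\alpha\otimes E/2$, with $E$ running over the matrix units. It acts as $x\mapsto x+q^{-2}\sum_{\alpha=1}^3\sigma^\alpha x\sigma^\alpha$ on the first factor and projects on $e_0$ in the second. Its $k_m$ form a basis. A real map on $n$ rungs can therefore be written in the corresponding product basis as $x\mapsto\sum c_{mm'}k_mxk_{m'}^\dagger$, with $c$ Hermitian and $\sum|c_{mm'}|\le C^n\|O\|_q$. Consequently

$$
\pm O\le C^n\|O\|_q\,\mathcal N^{\otimes n}.\tag{6}
$$

Before averaging, $e^{\tau H_\parallel}e^{-\tau H'(a)}$ is the time-ordered exponential over $0\le u\le\tau$ of minus

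$$H_0+\sum_jh_j(u)+\sum_X\Phi_X(u),\qquad O(u)=e^{uH_\parallel}Oe^{-uH_\parallel}.$$

A commutator with $h_{j,j+1}$ vanishes unless the Pauli string already meets that bond. It therefore adds at most one factor to the string, and $\|[h_{j,j+1},O]\|_q\le CJq\|O\|_q$.

Expand $O(u)$ in nested commutators, starting from an interval of at most four rungs. Order $m$ has at most $5\cdot6\cdots(m+4)\le5^mm!$ terms, each supported on an interval at most $m$ rungs longer. Since $\tau Jq=R^{-3}$, their total norm is at most $(CR^{-3})^m\|O\|_q$.

Multiply each term supported on an interval $Y$ by $\prod_{j\in Y}z_j$, where $|z_j|\le R$. Do the same for $O_1$ and $O_2$, but leave $H_0$ and the zeroth-order terms $h_j$ unchanged. The terms now have the following sizes:

- We have $\|h_j\|_q\le1/\tau$, and the corrections to $h_j$ total at most $C/(R\tau)$.
- The terms from $\Phi_XP_{X^+}$ total at most $CR^4q^8\varepsilon J\le1/\tau$.
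- The terms from $\Phi_X(1-P_{X^+})$ total at most $CU/R^4$. They vanish in column $\eta$ unless $\eta$ differs from $e_0$ somewhere in $X^+$.

If $\eta$ differs from $e_0$ on $m$ rungs, the last group contributes at most $CmU/R^4$ to its column, whereas $H_0\ge mU/2$ there. Together, these terms and $H_0$ therefore generate a contraction. On $n$ rungs each infinitesimal time step has norm at most $1+Cn\,du/\tau$. Including $\Lambda$ and the factors $1+O_{1,2}$, we get

$$\|M(z)\|_q\le C^n.$$

At $z=0$, $M$ is a tensor product of the maps $F=e^{-\tau h_j}e^{-\tau H_0}\Lambda$. Here

$$e^{-\tau h_j}x=x+\tfrac14\big(e^{1/q^2}-1\big)\sum_{\alpha=0}^3\sigma^\alpha x\sigma^\alpha ,$$

so $e^{-\tau h_j}P_{\{j\}}\ge\mathcal N/4$. The map $F$ differs from $e^{-\tau h_j}P_{\{j\}}$ by at most $C(e^{-\tau U/2}+q^2\varepsilon)$ in the weighted norm. By (6), $F\ge\mathcal N/5$ for large $R$.

Sort the Taylor series of $M(z)$ by the set of variables that occur, and put $z=1$. Each part factorizes into real maps $M_Y$ on the maximal intervals $Y$ of that set and a factor $F$ on every other rung. The average over links factorizes in the same way. Cauchy's estimate gives $\|M_Y\|_q\le[C/(R-1)]^{|Y|}$. Fix $R$ large enough that (6) yields

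$$\pm M_Y\le6^{-|Y|}F^{\otimes|Y|}.$$

We finish with an operator version of Dobrushin's induction [14]. Let $M^{(n)}$ be the sum restricted to the first $n$ rungs, with $M^{(0)}=1$. Then

$$M^{(n)}=M^{(n-1)}\otimes F+\sum_{m=1}^{n-1}M^{(n-m-1)}\otimes F\otimes M_{[n-m+1,n]}+M_{[1,n]}.$$

Suppose that $M^{(l)}\ge\frac12M^{(l-1)}\otimes F\ge0$ for all $l<n$. The term containing an interval of length $m$ is then at least $-3^{-m}M^{(n-1)}\otimes F$. Since $\sum_{m\ge1}3^{-m}=\frac12$, the hypothesis holds for $n$ as well. Thus $M=M^{(L)}$ is CP. ∎

We can now pass to a classical model. Put $a_e\in{\rm SU}(2)$ on every positively oriented edge $e=(u,v)$ of the space-time lattice $\{1,\dots,L\}\times\mathbb Z_N$, and define

$$Z(a)={\rm Tr}\Big[\prod_{m=1}^N\Big(e^{-\tau H'(a_{\cdot,m})}\bigotimes_j{\rm Ad}(a_{(j,m),(j,m+1)})\Big)(1+O_1)(1+O_2)\Big].$$

This is a polynomial in the entries of the links. It is invariant under $a_e\to g_u^{-1}a_eg_v$, provided $g=1$ at the vertices where $O_1$ and $O_2$ act. Let $Z_0(a)$ be the average of $Z$ after replacing every $a_e$ by $a_ee^{\varepsilon\mathbf n_e\cdot\boldsymbol\sigma}$. It is the trace of a product of rotations and maps of the type in Lemma 1, so $Z_0\ge0$.

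On each link, the averaging multiplies the component in the representation of dimension $d$ by

$$\frac{\sinh d\varepsilon}{d\sinh\varepsilon}=\prod_{m\ge1}\left[1+\frac{(d^2-1)\varepsilon^2}{\pi^2m^2+\varepsilon^2}\right].$$

The numbers $d^2-1$ are the eigenvalues of minus the Laplacian on SU(2). The inverse operation is thus a product of resolvents, and is convolution with a class function $k$. This function is smooth because its coefficients decay exponentially. It is strictly positive because every resolvent kernel is a probability density and the first is bounded below.

Inverting the average and using gauge invariance gives, with Haar measures,

$$
Z(a)=\int db\,Z_0(b)\int dg\,\exp\Big[-\sum_e\phi_e(g_u^{-1}a_eg_v)\Big],\qquad\phi_e(x)=-\log k(xb_e^{-1}).\tag{7}
$$

The inner integral is a frustrated classical SU(2) model. Its spins are held fixed at the vertices of $O_1$ and $O_2$, when these are present. The derivatives of $\phi_e$ through fourth order have bounds that depend only on $\rho$. The next two lemmas use only these bounds, on which constants may now depend.

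**Lemma 2.** *Let $Q$ be a square. Let $\mathcal A,\mathcal A'$ be smooth ${\rm su}(2)$ connections that agree outside a compact subset of its interior. On a lattice of spacing $1/\ell$, take the links to be their parallel transporters. Let $Z_Q$ be the classical partition function in $Q$ with the outside spins fixed. Then $Z_Q(\mathcal A')/Z_Q(\mathcal A)\to1$ as $\ell\to\infty$, uniformly in the $\phi_e$ and the fixed spins.*

*Proof.* Choose a smooth cutoff $\chi$, supported inside $Q$ and equal to one on the support of $\mathcal A'-\mathcal A$. We work near the support of $\chi$ and measure distances in lattice spacings. Brackets denote the classical expectation. The symbol $o(1)$ refers to $\ell\to\infty$ with all other scales fixed. Every estimate is uniform along the segment from $\mathcal A$ to $\mathcal A'$.

Use the basis $T_\alpha=-i\sigma^\alpha/2$, in which the Lie bracket is the cross product. Regard the energy of an edge as a function of the pair $(g_u,a_eg_v)$. Let $\partial_w$ be the derivative under left multiplication of the second entry by $e^{\theta w}$, and $\mathcal R_w$ the derivative under left multiplication of both. Then $\mathcal R_w\phi_e=0$ and $[\mathcal R_w,\partial_{w'}]=\partial_{w'\times w}$. Define

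$$I_e(w)=\partial_w\phi_e,\qquad K_e(w',w)=\partial_{w'}\partial_w\phi_e,$$

and, for edge fields, $I(A)=\sum_eI_e(A_e)$ and $K(B,A)=\sum_eK_e(B_e,A_e)$.

For $f$ supported inside $Q$, let $\mathcal D_f$ generate $g_v\to e^{\theta f(v)}g_v$. On edge $e$ it equals $\mathcal R_{f(u)}+\partial_{\nabla_ef}$, where $\nabla_ef={\rm Ad}(a_e)f(v)-f(u)$. Write $I_f=I(\nabla f)$, and evaluate $f$ at $u$ in cross products. Integration by parts and the commutation rule give

$$
\langle\mathcal D_fO\rangle=\langle O\,I_f\rangle,\qquad\mathcal D_fI(A)=K(\nabla f,A)+I(A\times f).\tag{8}
$$

We first record a Mermin–Wagner estimate [15]. Let $f$ be $w$ times a logarithmic cutoff of radius $r$, equal to one on $e$. By (8), $\langle I_f^2\rangle\le C/\log r+o(1)$. Hence $|\langle\mathcal R_wO\rangle|\le C(\log r)^{-1/2}+o(1)$ when $O$ is a component of $I_e$ or $K_e$. Since $r$ is arbitrary, there are bounded numbers $\kappa_e$ such that, for unit vectors,

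$$
\langle I_e(w)\rangle=o(1),\qquad\langle K_e(w',w)\rangle=\kappa_e\,w'\cdot w+o(1).\tag{9}
$$

Next let $B$ be an edge field supported in a box of side $O(r)$, with $|B|\le C/r$ and differences at most $C/r^2$ between neighboring parallel edges. For large $\ell$ we claim that

$$
\langle I(B)^4\rangle\le C,\qquad\text{with $C$ independent of }r.\tag{10}
$$

It suffices to treat one direction and one color. After rescaling by a constant, write $B_e=\Delta_e\alpha\,\sin\beta(u)\,T_3$, where $\Delta_e$ is the ordinary lattice difference. The functions $\alpha,\beta$ have differences $O(1/r)$ and vanish outside a larger box, and $\alpha$ is linear on the support of $\beta$.

The substitution $g\to e^{\alpha T_1}e^{\beta T_2}g$ changes the energy by $I(A)+O(1)$, with

$$A=\Delta\beta\,T_2+\Delta\alpha\,(\cos\beta\,T_1+\sin\beta\,T_3).$$

Hence $\langle e^{-I(A)}\rangle\le C$. The field $B$ is the mean of the two fields $A$ belonging to $(\alpha,\beta)$ and $(-\alpha,-\beta)$. Schwarz's inequality gives $\langle e^{-I(B)}\rangle\le C$. Reversing $\beta$ gives the opposite sign, and (10) follows.

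The central step concerns a field $A$ supported near the support of $\chi$, with $|A|\le C/\ell$ and neighboring differences at most $C/\ell^2$. We show that

$$
\langle I(A)^2\rangle\ge\langle K(A,A)\rangle-o(1).\tag{11}
$$

Fix a smooth $\psi$ supported in the unit disc with $\int\psi^2=1$. For each lattice point $y$ and direction $\mu$, put $\alpha(x)=\psi((x-y)/r)$ and $\beta(x)=\alpha(x)(x_\mu-y_\mu)/r$. Define

$$\mathcal L_r=\frac1r\sum_{y,\mu}A^3_{y,\mu}\big(\mathcal D_{\alpha T_1}\mathcal D_{\beta T_2}-\mathcal D_{\beta T_1}\mathcal D_{\alpha T_2}\big)+\text{cyclic},$$

where "cyclic" refers to the three colors. By (8), $\langle\mathcal L_rO\rangle=\langle Y_rO\rangle$, where $Y_r$ is obtained by replacing each $\mathcal D_f\mathcal D_{f'}$ by

$$
I_fI_{f'}-K(\nabla f',\nabla f)-I(\nabla f\times f').\tag{12}
$$

The variables (12) are bounded in $L^2$ by (10). Two of them are orthogonal when their centers are more than $Cr$ apart, because one does not involve the spins differentiated in the other. Thus

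$$\langle Y_r^2\rangle\le C(r\ell)^{-2}\ell^2r^2=C.$$

When $\mathcal L_r$ acts on a function of one edge, the terms $\alpha\beta\,\mathcal R_{T_1}\mathcal R_{T_2}$ cancel. In particular, $|\mathcal L_rK_e|\le C/\ell$. The combination $\alpha\Delta\beta-\beta\Delta\alpha$ equals $\alpha(u)\alpha(v)/r$ in direction $\mu$ and zero in the other direction. Also $r^{-2}\sum_y\alpha(u)\alpha(v)=1+O(1/r)$. Collecting the terms with one gradient gives, for any edge field $B$ and $\ell\ge r^2$,

$$
\begin{aligned}
\mathcal L_rI(B)={}&\sum_eA_e^3\big[K_e(T_2,B_e\times T_1)-K_e(T_1,B_e\times T_2)-K_e(T_3,B_e)\big]\\
&+\text{cyclic}+O\Big(\frac{\sum_e|B_e|}{r\ell}\Big).
\end{aligned}\tag{13}
$$

By (9), the square bracket has expectation $\kappa_eB_e^3+o(1)|B_e|$. With $\kappa=\sum_e\kappa_e|A_e|^2$, it follows that

$$\langle Y_rI(A)\rangle=\kappa+O(1/r)+o(1).$$

For $r'>r$ we compute $\langle Y_rY_{r'}\rangle=\langle\mathcal L_rY_{r'}\rangle$. The coefficients of the variables (12) in $Y_{r'}$ have total size $O(\ell/r')$.

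- The last terms of (12) sum to $I(A')$, with $A'=A+O(1/(r'\ell))$. They contribute $\kappa+O(1/r)+o(1)$.
- The middle terms contribute $O(1/r')$, since $|\mathcal L_rK_e|\le C/\ell$.
- In $\mathcal L_r(I_fI_{f'})$, suppose one derivative acts on each factor. By (8) and (10), each resulting factor has $L^2$ norm $O(r/r')$. There are $O(r'^2)$ relevant centers, each with coefficient $O(1/(r\ell))$. Summing over $Y_{r'}$ gives $O(r/r')$.
- Suppose both derivatives act on one factor, say $I_{f'}$. By (13), the result is a combination of the $K_e$ with total coefficient $O(r'/\ell)$, plus an error $O(r'/(r\ell))$. By (8) and (9), $\langle I_fK_e\rangle=O(1/r')+o(1)$. These terms contribute $O(1/r)+o(1)$.

Therefore

$$\langle Y_rY_{r'}\rangle=\kappa+O(1/r+r/r')+o(1).$$

Let $Y$ be the mean of $Y_r$ over $r=n,n^2,\dots,n^n$. Both $\langle Y^2\rangle$ and $\langle YI(A)\rangle$ equal $\kappa+O(1/n)+o(1)$. Expanding $\langle(I(A)-Y)^2\rangle\ge0$ proves (11), because $n$ is arbitrary and $\langle K(A,A)\rangle=\kappa+o(1)$.

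It remains to show that the current vanishes. For a one-form $\mathcal B$, let $\mathcal J(\mathcal B)=\langle I(\mathcal B/\ell)\rangle$, with $\mathcal B$ sampled on the edges. Take $A=\nabla f$ in (11), where $f$ is a function of the continuum coordinates in $Q$, bounded in $C^2$. By (8),

$$\mathcal J\big((df+\mathcal A\times f)\times f\big)\ge-o(1).$$

Discretization errors are $O(\ell^{-2})$ per edge and are negligible by (9). Apply this inequality to

$$f=\eta\,[\cos(\nu x_\mu+\theta)T_1+\sin(\nu x_\mu+\theta)T_2].$$

Adding the cases $\theta=0$ and $\theta=\pi/2$, and using both signs of $\nu$, gives

$$2|\nu|\,|\mathcal J(\eta^2T_3dx_\mu)|\le|\mathcal J(\eta^2(\mathcal A+\mathcal A^3T_3))|+o(1).$$

The same holds for the other colors. Let $m_*$ be the supremum of $|\mathcal J(\chi^2b\,T_\alpha dx_\mu)|$ over $\alpha$, $\mu$ and functions with $\|b\|_{C^2}\le1$. The squares of $\eta=\chi(1\pm b)/2$ differ by $\chi^2b$. Hence $|\nu|m_*\le Cm_*+o(1)$, with $C$ independent of $\nu$. Taking $\nu=2C$ gives $m_*=o(1)$.

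Along the segment from $\mathcal A$ to $\mathcal A'$, the derivative of $\log Z_Q$ is $-\mathcal J(\mathcal A'-\mathcal A)+o(1)=o(1)$. This proves the lemma. ∎

We now turn this local insensitivity into exponential bounds. Let $\omega=e^{\pi T_3}$ be the rotation by $\pi$ about the $z$ axis. It generates a group $\Gamma$ of order four.

**Lemma 3.** *There is an integer $\ell$, depending only on the derivative bounds, such that the following hold when $N\ge100\ell$ is a multiple of $\ell$.*

*(a) Inserting $\omega$ on one row of temporal links multiplies the classical partition function by at least $1-CLNe^{-N/100\ell}$.*

*(b) Suppose spins are fixed on two groups of at most three adjacent vertices, a large spatial distance $d$ apart. Rotating the first group by $\omega$ multiplies the partition function by $1+O(e^{-d/30\ell})$.*

*Proof.* Add columns with $\phi_e=0$ to obtain a torus whose width is a multiple of $\ell$ and at least $\max(2L,100\ell)$. Divide it into $\ell\times\ell$ blocks with corners at plaquette centers, and measure distances in units of $\ell$.

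Assign $h_s\in\Gamma$ to each block side $s$. We interpolate these variables to the lattice, in the manner of Lüscher [16]. First put $h_s$ on every edge crossing $s$, and $1$ on the other edges. The holonomy around a corner $c$ is then $\omega^{m_c}$, with $m_c\in\{0,1,2,3\}$. Let $\vartheta_c$ be the polar angle about $c$. Let $\zeta_c$ be a smooth radial cutoff, equal to one near $c$ and zero beyond distance $1/4$. Multiply each link by

$$\exp\Big(-\tfrac12T_3\sum_cm_c\int_e\zeta_c\,d\vartheta_c\Big),$$

and call the result $a(h)$. This construction is covariant under $\Gamma$-valued gauge transformations that are constant on blocks. The untwisted and twisted models both have $m_c=0$ everywhere.

Let $Q_s$ be the square of side 2 centered on $s$. There $a(h)$ has the same plaquette holonomies as the smooth abelian connection

$$\mathcal A(h)=\tfrac12T_3\sum_cm_c(1-\zeta_c)\,d\vartheta_c,$$

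summed over nearby corners. The two are therefore gauge equivalent.

Suppose $h'$ differs from $h$ only at $s$, whose endpoints are $c,c'$. The fields $a(h)$ and $a(h')$ agree on a collar of $\partial Q_s$. On that collar,

$$\mathcal A(h')-\mathcal A(h)=v^{-1}dv,\qquad v=\exp\big[\tfrac12T_3(\Delta m_c\,\vartheta_c+\Delta m_{c'}\,\vartheta_{c'})\big].$$

The map $v$ is single valued because $\Delta m_c+\Delta m_{c'}$ is divisible by four. Since SU(2) is simply connected, $v$ extends smoothly over $Q_s$.

It follows that $a(h)$ and $a(h')$ are gauge equivalent to smooth connections that agree on the collar. The two lattice gauge transformations differ there only by an abelian constant, which we can remove. Only finitely many pairs of connections occur. By Lemma 2, for any $\delta>0$ we can choose $\ell$ so that

$$F_s=\frac{Z_{Q_s}(h)}{\frac14\sum_{h'_s}Z_{Q_s}(h')}\in[1-\delta,1+\delta].$$

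The ratio $F_s$ is gauge covariant. It depends only on the spins bordering $Q_s$ and on sides within distance 3 of $s$.

Inside the full partition function we may thus replace $h_s$ by an independent uniform element of $\Gamma$, at the price of a factor $F_s$. Split this factor as

$$F_s=(1-\delta)+(F_s-1+\delta),$$

and call $s$ *bad* in the second term. Carry out this step for all sides in a fixed order, skipping any side within distance 10 of one already bad. The skipping ensures that no earlier factor depends on the spins being integrated.

The result is a sum of nonnegative terms $Z_{\mathcal S}(h)$, indexed by the set $\mathcal S$ of bad sides. Each term is invariant under block gauge transformations. It depends on the original $h$ only within distance 10 of $\mathcal S$.

At each step the bad branch carries at most a fraction $4\delta$ of the current weight, for $\delta\le\frac12$. So the terms in which $n$ specified sides are bad carry at most a fraction $(4\delta)^n$ of the total. Join bad sides within distance 30 into clusters. There are at most $C^n$ connected sets of $n$ sides through a given side. Fix $\delta$ so that $4C\delta\le e^{-1}$. A cluster of size at least $n$ through a given side then has relative weight at most $e^{-n}$.

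If every cluster has fewer than $N/100\ell$ members, no cluster neighborhood wraps around the time direction. The twist can then be gauged away near each cluster separately, and $Z_{\mathcal S}$ is the same in the twisted and untwisted models. Summing over the starting side of a larger cluster proves (a).

For (b), declare bad at the outset, with no extra factor, every side whose square contains a fixed spin. Suppose no cluster joins the two groups. A block gauge transformation equal to $\omega$ near the first cluster and $1$ elsewhere rotates the first group. It changes no side on which $Z_{\mathcal S}$ depends. A cluster that does join the groups contains at least $d/30\ell-C$ further bad sides, which proves (b). ∎

We can now prove the theorem. Since $Z_0\ge0$, the bounds of Lemma 3 pass through the integral (7). The operator $W$ commutes with rotations, so part (a) with $O_1=O_2=0$ gives

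$${\rm Tr}\big[(1-\cos\pi S^z_{\rm tot})\,e^{-N\tau H}\big]\le CLNe^{-N/100\ell}\,{\rm Tr}\,e^{-N\tau H}.$$

Every term on the left is nonnegative, and the lowest half-filled state with $S^z_{\rm tot}=1$ enters with coefficient 2. Letting $N\to\infty$ at fixed $L$ yields

$$\Delta_{\rm spin}\ge\frac1{100\,\ell\,\tau}=\gamma J.$$

For the upper bound, let $V=\sum_XV_X$. The ground-state energy is nonpositive, and $P_XV_XP_X=0$. Hence

$$\langle H_0\rangle\le-\langle V\rangle\le Ct\,(L\langle H_0\rangle/U)^{1/2},$$

and both sides of the first inequality are at most $CLJ$. Each $S^z_{j,\lambda}$ takes the ground state into the spin-one sector. The variational principle gives

$$\Delta_{\rm spin}\sum_{j,\lambda}\langle(S^z_{j,\lambda})^2\rangle\le\tfrac12\sum_{j,\lambda}\langle[S^z_{j,\lambda},[H,S^z_{j,\lambda}]]\rangle=-\tfrac14\langle V\rangle .$$

The sum on the left equals $(L-\langle H_0\rangle/U)/2\ge L/4$. Thus $\Delta_{\rm spin}\le CJ$ with an absolute constant.

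For the spin correlations, let $B_j$ be either $S^x_{j,1}-S^x_{j,2}$ or $i(S^x_{j,1}+S^x_{j,2})$, extended by zero to the unphysical states. Both are real and odd under $\omega$. The map $WB_jW^{-1}$ is supported on at most three rungs. Its norm is bounded, because $B_j$ commutes with $H_0$ and $\Omega$ only raises $H_0$. Take

$$O_1=c\varepsilon\,WB_jW^{-1},\qquad O_2=c\varepsilon\,WB_lW^{-1},$$

with $c$ a small absolute constant. Rotating the first group of fixed spins reverses the sign of $O_1$. Since $\langle B_j\rangle=0$, Lemma 3(b) gives

$$\frac{1-c^2\varepsilon^2\langle B_jB_l\rangle}{1+c^2\varepsilon^2\langle B_jB_l\rangle}=1+O(e^{-|j-l|/30\ell})$$

at inverse temperature $N\tau$, uniformly in $N$. Let $N\to\infty$, take linear combinations, and use rotation invariance. This proves (2) with $\xi=30\ell$. ∎

For comparison, consider the pair field correlations $D_{xx}$ and $D_{yx}$ of Ref. [2]. They have the form $\langle AB\rangle$, where $B$ adds a singlet on a rung and $A$ removes one from a rung or a chain bond. Their decay follows from (3) by the standard argument of Hastings and Koma [17].

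Let $d\ge1$ be the distance between the two supports. Both operators create states of excitation energy at least $U/2$, so for every $\alpha>0$,

$$|\langle AB\rangle|\le C\int\frac{du}{|u|}\,e^{-\alpha u^2}\,\|[e^{iuH}Ae^{-iuH},B]\|+Ce^{-U^2/16\alpha}.$$

The Lieb–Robinson bound is independent of on-site terms [18] and bounds the commutator by $C(Ct|u|)^d/d!$. Taking $\alpha=tU/d$ gives

$$|\langle AB\rangle|\le C(Ct/U)^{d/2}.$$

The pair correlation length is therefore $O(1/\log(U/t))$.

To summarize, the half-filled two-chain Hubbard model at strong coupling has a spin gap of order $t^2/U$ and a spin correlation length bounded independently of $U$, for every nonzero interchain hopping. This establishes the large-$U$ behavior reported in Ref. [2] for all lengths. The constant $C_0$ is large and the exponent 32 has not been optimized, so the theorem does not reach the value $U=8t_y$ used there. It makes no statement about singlet excitations or the doped ladder.

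The mechanism behind Lemma 2, that noncommuting rotations destroy the stiffness, is due to Polyakov [19]. Exponential decay was recently proved for ferromagnetic classical O($n$) models with $n\ge3$ [20]. Those proofs are the closest precedents for Lemmas 2 and 3. We have given a separate argument because the models in (7) are arbitrarily frustrated.

---

[1] E. Dagotto and T. M. Rice, Science **271**, 618 (1996).

[2] R. M. Noack, S. R. White and D. J. Scalapino, Phys. Rev. Lett. **73**, 882 (1994); arXiv:cond-mat/9401013.

[3] R. M. Noack, S. R. White and D. J. Scalapino, Physica C **270**, 281 (1996); M. Dolfi, B. Bauer, S. Keller and M. Troyer, Phys. Rev. B **92**, 195139 (2015).

[4] L. Balents and M. P. A. Fisher, Phys. Rev. B **53**, 12133 (1996); H.-H. Lin, L. Balents and M. P. A. Fisher, Phys. Rev. B **58**, 1794 (1998).

[5] D. A. Yarotsky, Commun. Math. Phys. **261**, 799 (2006). The treatment of relatively bounded terms by Cauchy estimates in Lemma 1 also draws on this paper.

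[6] W. De Roeck and M. Salmhofer, Commun. Math. Phys. **365**, 773 (2019).

[7] OpenAI, *The periodic spin-one Haldane gap*, preprint (2026), github.com/openai/math.

[8] S. Lu, arXiv:2611.11049; T. Grover, arXiv:2611.07400.

[9] E. H. Lieb, Phys. Rev. Lett. **62**, 1201 (1989).

[10] T. Grover, *Rigorous lower bound on the Mott gap in the Hubbard model on arbitrary graphs*, arXiv:2612.19847, Eq. (2), with the hopping norm bounded by $3t$.

[11] E. H. Lieb, Phys. Rev. Lett. **73**, 2158 (1994).

[12] C. Vafa and E. Witten, Nucl. Phys. B **234**, 173 (1984).

[13] J. R. Kirkwood and L. E. Thomas, Commun. Math. Phys. **88**, 569 (1983).

[14] R. L. Dobrushin, Amer. Math. Soc. Transl. Ser. 2 **177**, 59 (1996). For a related positivity argument for operators, see A. Bakshi, A. Liu, A. Moitra and E. Tang, arXiv:2403.16850.

[15] N. D. Mermin and H. Wagner, Phys. Rev. Lett. **17**, 1133 (1966); R. L. Dobrushin and S. B. Shlosman, Commun. Math. Phys. **42**, 31 (1975).

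[16] M. Lüscher, Commun. Math. Phys. **85**, 39 (1982).

[17] M. B. Hastings and T. Koma, Commun. Math. Phys. **265**, 781 (2006).

[18] B. Nachtergaele, H. Raz, B. Schlein and R. Sims, Commun. Math. Phys. **286**, 1073 (2009).

[19] A. M. Polyakov, Phys. Lett. B **59**, 79 (1975).

[20] OpenAI, *Exponential decay in two-dimensional classical O(n) models*, preprint (2026), github.com/openai/math; J. Ding, F. Huang and P. Yang, arXiv:2611.04908; R. Li, arXiv:2612.44513.
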